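# Anomalous reaction orders in the fast transport limit of stochastic RDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study reaction-diffusion systems on $\mathbb Z^d$, $d\ge3$, in which a multiplicative white noise acts on the same fast time scale as the diffusion. We prove an averaging principle for every noise intensity below the weak disorder threshold, and this range is sharp up to its endpoint. Averaging can change the order of a reaction: the term $u^k$ is replaced by a multiple of $v^{\min(k,p)}$, where $p$ decreases strictly with the noise intensity. We deduce the critical exponents of the extinction transition in the whole weak disorder phase, including the threshold.

## 1. Introduction

The law of mass action gives a reaction of order $k$ the rate $u^k$, where $u$ is the concentration. It describes a well-mixed medium, and one expects to recover it from a spatial model when transport is much faster than reaction. For stochastic reaction-diffusion equations (RDEs) in a bounded domain, a result of this type was proved by Cerrai and Freidlin [7]. There the noise stays of order one while the diffusion becomes large. The solution becomes constant in space, and the limiting coefficients are space averages of the original ones.

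If the rates fluctuate as quickly as the transport acts, the solution never becomes flat. One may then ask for which noise intensities a closed macroscopic kinetics exists, and whether it is still of mass action type. We study these questions for the equation

$$
du_\varepsilon=\Big[\frac1\varepsilon\Delta u_\varepsilon+f(u_\varepsilon)-\kappa_\varepsilon u_\varepsilon^k\Big]dt+\frac{\beta}{\sqrt\varepsilon}\,u_\varepsilon\,dw(t,x),\qquad x\in\mathbb Z^d,\ d\ge3. \tag{1.1}
$$

Here $\Delta u(x)=\sum_{|x'-x|=1}(u(x')-u(x))$, the order $k$ is a real number larger than $1$, and the $w(\cdot,x)$ are independent Brownian motions. The unknown may have $N$ nonnegative components, coupled through $f$ and driven by independent noises. Products and powers are taken componentwise.

The fast part of (1.1) is the parabolic Anderson model. For $\beta$ below a threshold $\beta_c$, it has a stationary solution $\Psi$ with mean one. We set

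$$
p=p(\beta)=\sup\{q:\mathbb E\,\Psi(0,0)^q<\infty\},\qquad n=\min(k,p),
$$

and we choose

$$
\kappa_\varepsilon=1\ \ (k<p),\qquad \kappa_\varepsilon=\frac{p-1}{|\log\varepsilon|}\ \ (k=p),\qquad \kappa_\varepsilon=\varepsilon^{\frac{k-p}{p-1}}\ \ (k>p). \tag{1.2}
$$

When $f$ is linear, this only fixes the unit in which concentrations are measured.

Our main result, Theorem 4.1, says that for every $\beta<\beta_c$ and every $k>1$,

$$
u_\varepsilon(t,x)-v(t,\sqrt\varepsilon x)\,\Psi(t/\varepsilon,x)\longrightarrow0,
$$

where $v$ solves the deterministic equation

$$
\partial_tv=\Delta v+\hat f(v)-\hat c\,v^{\,n}\quad\text{in }\mathbb R^d,\qquad \hat f(v)=\mathbb Ef(v\Psi(0,0)), \tag{1.3}
$$

with $0<\hat c<\infty$. For $k<p$, the last term is the usual average of $u^k$. For $k>p$, that average is infinite, and **the averaged reaction has order $p$ instead of $k$**. This happens at every noise intensity if $k$ is large. It also happens for the quadratic reaction, on a nonempty interval $(\beta_2,\beta_c)$. For $\beta>\beta_c$, the solution tends to zero in probability.

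We then apply this result to the scalar equation

$$
dU=(\Delta U+bU-U^k)\,dt+\beta U\,dB, \tag{1.4}
$$

which defines the multiplicative noise universality class of [11, 20]. Let $\varrho(b)$ be the density of its largest stationary state, and let $m(t)$ be the density at time $t$ when $b=0$. For $\beta<\beta_c$ and $k\ne p$, we prove that

$$
\varrho(b)\sim(b/\hat c)^{\frac1{n-1}}\quad(b\downarrow0),\qquad m(t)\sim\big(\hat c\,(n-1)\,t\big)^{-\frac1{n-1}}\quad(t\to\infty). \tag{1.5}
$$

There is a logarithmic correction when $k=p$. At $\beta=\beta_c$, both exponents equal $d/2$ for every $k\ge1+2/d$.

As far as we know, the earlier results on these questions are heuristic, numerical or of mean-field type. The perturbative renormalization group assigns mean-field exponents to the weak noise phase [11, 20]. For all-to-all coupling, Birner et al. [5] found an exponent that depends on the noise; see also [22]. Swartz, Ottino-Löffler and Kardar [24] proposed this effect as the origin of the empirical growth law of Richards, $\dot v=av-cv^\gamma$. Equation (1.3) derives that law in finite dimension. Rigorous large-scale limits for related nonlinear equations have been obtained under second moment or small noise conditions [8, 12]. Persistence and extinction for a related superprocess are studied in [13].

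For discrete-time directed polymers, Junk and Lacoin [17] proved that the analogue of $\Psi$ has a tail comparable to $z^{-p}$. Lemmas 3.1, 3.3, 3.4 and 5.3 below are continuous-time counterparts of results in [14–17] and use ideas from those papers. We include their proofs. We also need exact joint tail asymptotics, which we prove in the spirit of Kesten's renewal theory [18].

The main difficulty is that, for $k>p$, the reaction takes place only in very high and very rare peaks, so its rate cannot be read from the local equilibrium. We bound the rate from above by switching the reaction on only for a fixed time before the observation. We then show that this bound is asymptotically exact, because a peak is unlikely to be rebuilt long after it first appears.

We work on the lattice throughout. We do not treat boundary noise, nor the exponents for $\beta>\beta_c$.

## 2. Notation and assumptions

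We write $|\cdot|_q$ for the norm of $\ell^q(\mathbb Z^d)$, $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, and $\langle\mu,\ell\rangle=\sum_x\mu(x)\ell(x)$. The indicator of the site $x$ is $e_x$, and $\mathcal P$ is the set of probability vectors on $\mathbb Z^d$. Numbers are identified with constant configurations. The semigroup $P_t=e^{t\Delta}$ has kernel $P_t(x)\le Ct^{-d/2}$. Positive constants $c$ and $C$ may change from line to line.

Let $B(\cdot,x)$ be independent two-sided Brownian motions, with filtration $\mathcal F_t$. We denote by $Z_{s,t}$ the solution operator of

$$
dy=\Delta y\,dt+\beta y\,dB, \tag{2.1}
$$

and set $Z_t=Z_{0,t}$. By the Feynman–Kac formula, the kernel of $Z_t$ is nonnegative, has mean $P_t$, and has the same law as its transpose. For $\ell\ge0$, $y_t=Z_t\ell$, $q\ge1$ and $s\le t$,

$$
\|y_t(x)\|_q\le e^{(q-1)\beta^2t/2}P_t\ell(x), \tag{2.2}
$$

$$
y_t(x)\ge y_s(x)\exp\big(\beta(B(t,x)-B(s,x))-(2d+\beta^2/2)(t-s)\big). \tag{2.3}
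$$

Moreover, $e^{2dt}y_t(x)$ is a submartingale. If $\ell$ is summable, $|y_t|_1$ is a continuous martingale with bracket $\beta^2\int_0^t|y_s|_2^2\,ds$. We set

$$
M_t=|Z_te_0|_1,\qquad W(x)=\lim_{t\to\infty}|Z_te_x|_1,\qquad W_0=W(0).
$$

Since $\mathbb E[W_0|\mathcal F_t]=M_t\,\mathbb EW_0$, the mean of $W_0$ is $0$ or $1$. In the second case we say that *weak disorder* holds. Averaging over an independent part of the noise lowers $\beta$. Hence there is a $\beta_c$ such that weak disorder holds for $\beta<\beta_c$ and fails for $\beta>\beta_c$. In weak disorder, transposition shows that

$$
\Psi(t,x)=\lim_{s\to-\infty}Z_{s,t}1(x)
$$

exists, that $\Psi(t,\cdot)$ has the law of $W$, and that $\Psi(t,x)-Z_{t-T,t}1(x)$ has the law of $W_0-M_T$.

Define $\beta_2$ by $\beta_2^2\int_0^\infty P_{2t}(0)\,dt=1$. Then $M_t$ is bounded in $L^2$ exactly when $\beta<\beta_2$ [10]. Birkner and Sun [3, 4] proved that $\beta_2<\beta_c$ in every dimension $d\ge3$. We use this last fact only in Remark 4.2 and Theorem 5.2.

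Next, let $S_{s,t}$, with $S_t=S_{0,t}$, be the solution flow of

$$
dU=(\Delta U-U^k)\,dt+\beta U\,dB.
$$

All our equations have unique nonnegative solutions whose means are bounded on bounded time intervals. They are limits of the solutions killed outside finite boxes (cf. [23]). In a box, division by $e^{\beta B(t,x)-\beta^2t/2}$ turns each scalar equation into a cooperative system of ordinary differential equations, so the comparison principle holds. It shows that $S_t\ell$ is increasing, concave and subadditive in $\ell\ge0$, and that

$$
|S_t\ell-S_t\ell'|\le Z_t|\ell-\ell'|. \tag{2.4}
$$

The solution of (1.4) is also increasing and concave in the initial datum.

For constant $\ell$ and $q\ge2$, Itô's formula and Hölder's inequality show that $a(t)=\mathbb E(S_t\ell(0))^q$ satisfies $a'\le C_qa-qa^{1+(k-1)/q}$. By monotonicity,

$$
\|S_t\ell(x)\|_q\le C_q\qquad\text{for all }\ell\ge0,\ t\ge1. \tag{2.5}
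$$

The mean loss caused by the reaction is

$$
\mathcal A_t\ell:=P_t\ell-\mathbb ES_t\ell=\int_0^tP_{t-s}\,\mathbb E(S_s\ell)^k\,ds. \tag{2.6}
$$

It is increasing and convex in $\ell$, and $\mathcal A_t\ell'-\mathcal A_t\ell\le P_t(\ell'-\ell)_+$.

We make the following assumptions on (1.1).

**Hypothesis 1.** We have $d\ge3$, $k>1$ and $0<\beta<\beta_c$, and $\kappa_\varepsilon$ is given by (1.2).

**Hypothesis 2.** The map $f:\mathbb R_+^N\to\mathbb R^N$ is of class $C^1$. For some $L$ and all $i,j$, we have $|\partial_jf_i|\le L$ and $|f_i(u)|\le Lu_i$.

**Hypothesis 3.** The initial data are deterministic, $0\le u_\varepsilon(0,\cdot)\le A$, and $u_\varepsilon(0,\lfloor\cdot/\sqrt\varepsilon\rfloor)\to v_0$ in the weak-$*$ topology of $L^\infty(\mathbb R^d)$.

We shall work in the fast time. Let $\delta=(\varepsilon\kappa_\varepsilon)^{1/(k-1)}$ and $B(t,x)=\varepsilon^{-1/2}w(\varepsilon t,x)$. Then $U_t=\delta u_\varepsilon(\varepsilon t)$ solves

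$$
dU=\big(\Delta U+\varepsilon\delta f(U/\delta)-U^k\big)dt+\beta U\,dB. \tag{2.7}
$$

Each component has its own independent copy of $Z$, $S$ and $\Psi$. By comparison,

$$
e^{-\varepsilon L(t-s)}S_{s,t}U_s\le U_t\le e^{\varepsilon L(t-s)}S_{s,t}U_s. \tag{2.8}
$$

Finally, we set $r(\delta)=\delta^n$ if $k\neq p$, and $r(\delta)=\delta^p|\log\delta|$ if $k=p$. The choice (1.2) gives $r(\delta)\sim\varepsilon\delta$.

## 3. A priori bounds

In this section we assume weak disorder. Under $\mathbb P_\mu$ we have $y_t=Z_t\mu$. We define

$$
\tau_z=\inf\{t:|y_t|_1\ge z\},\qquad \sigma_z=\inf\{t:|y_t|_\infty\ge z\},\qquad \pi(z)=\sup_{\mu\in\mathcal P}\mathbb P_\mu(\tau_z<\infty).
$$

For $\mu\in\mathcal P$, (2.2) gives $\operatorname{Var}|y_t|_1\le C_t|\mu|_\infty$. Therefore

$$
\mathbb P_\mu(\tau_2<\infty)\le\mathbb E|\langle\mu,W\rangle-1|\le\omega(|\mu|_\infty), \tag{3.1}
$$

where $\omega(\eta)=\inf_t\big(\mathbb E|W_0-M_t|+(C_t\eta)^{1/2}\big)$ tends to zero with $\eta$.

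**Lemma 3.1.** *We have $1<p\le1+4d/\beta^2$. For $z\ge1$ and $\mu\in\mathcal P$,*

$$
z^{-p}\le\pi(z)\le Cz^{-p},\qquad \mathbb P_\mu(\sigma_z<\infty)\le z^{-p}.
$$

*Proof.* By the strong Markov property, $\pi$ is submultiplicative. The variables $\langle\mu,W\rangle$, $\mu\in\mathcal P$, are uniformly integrable, and $z\,\mathbb P_\mu(\tau_z<\infty)=\mathbb E[\langle\mu,W\rangle;\tau_z<\infty]$. Thus $z\pi(z)\to0$. Also, (2.3) gives $\pi(z)\ge z^{-1-4d/\beta^2}$. By Fekete's lemma, there is a $p'\in(1,1+4d/\beta^2]$ with $z^{-p'}\le\pi(z)=z^{-p'+o(1)}$. Since $\mathbb P(W_0>z)\le\pi(z)\le z^{-q}\mathbb EW_0^q$ for $q\ge1$, we have $p'=p$.

Let $\psi(z)=\mathbb E(W_0-z)_+$. By convexity,

$$
\psi(z)\ge\sup_{\mu\in\mathcal P}\mathbb E(\langle\mu,W\rangle-z)_+\ge z\pi(2z)\ge2^{-p}z^{1-p}. \tag{3.2}
$$

If at time $\sigma_z$ we keep only the highest site, we get $\psi(zz')\ge z\,\mathbb P_\mu(\sigma_z<\infty)\psi(z')$. We iterate this inequality and use $\psi(z^j)\le C_qz^{j(1-q)}$ for $1<q<p$. This gives the bound for $\sigma_z$.

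Finally, (3.1) yields $\pi(2z)\le\omega(\eta)\pi(z)+(\eta z)^{-p}$. If $\eta$ is chosen so that $\omega(\eta)\le2^{-p-1}$, iteration shows that $z^p\pi(z)$ is bounded. ∎

**Lemma 3.2.** *Let $F$ be Lipschitz on $\mathbb R_+^j$ and vanish near the origin. For any sites $x_1,\dots,x_j$, the quantity*

$$
z^p\,\mathbb EF\big(W(x_1)/z,\dots,W(x_j)/z\big)
$$

*has a finite limit as $z\to\infty$. In particular, $\mathbb P(W_0>z)\sim c_Wz^{-p}$ with $c_W>0$.*

*Proof.* *Step 1: an invariant function.* For bounded $\phi$ on $\mathcal P$ and $z\ge1$, let

$$
Q_z\phi(\mu)=z^p\,\mathbb E_\mu[\phi(y_{\tau_z}/z);\tau_z<\infty].
$$

These operators are positive and uniformly bounded, and $Q_zQ_{z'}=Q_{zz'}$.

By scaling, we may assume that $F$ vanishes when the sum of its arguments is at most $1$. For a family $\vec\mu=(\mu_1,\dots,\mu_j)$ of nonnegative vectors with sum $\mu\in\mathcal P$, set

$$
\phi_z(\vec\mu)=z^p\,\mathbb EF(\langle\vec\mu,W\rangle/z).
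$$

These functions are translation invariant. They are also bounded and Lipschitz in $\ell^1$, uniformly in $z\ge1$. Indeed, only events $H$ with $\mathbb P(H)\le Cz^{-p}$ contribute to their values and increments, and $\mathbb E[W(x);H]\le z\mathbb P(H)+\psi(z)\le Cz^{1-p}$. The strong Markov property gives, for $z,z'\ge1$,

$$
\phi_{zz'}(\vec\mu)=z^p\,\mathbb E_\mu[\phi_{z'}(Z_{\tau_z}\vec\mu/z);\tau_z<\infty]. \tag{3.3}
$$

For $j=1$, this reads $\phi_{zz'}=Q_z\phi_{z'}$.

Take for a moment $j=1$ and $F(s)=(s-1)_+$. By (3.2), $\phi_z(\mu)\ge(|\mu|_\infty/2)^p$. Let $h$ be a pointwise subsequential limit of $R^{-1}\int_0^R\phi_{e^s}\,ds$ as $R\to\infty$. Then $h$ is bounded, Lipschitz and translation invariant, and

$$
Q_zh=h,\qquad h(\mu)\ge(|\mu|_\infty/2)^p.
$$

By (3.1), $Q_21\le\frac12+Ch$. Iterating, we obtain

$$
Q_z1\le Ch+C/z. \tag{3.4}
$$

*Step 2: concentration at one site.* Let $\mathcal K_\eta=\{\mu\in\mathcal P:|\mu|_\infty\ge\eta\}$. We claim that for each $\theta\in(0,1)$,

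$$
Q_z1_{\mathcal K_{1-\theta}}\ge c_\theta h-C_\theta/z. \tag{3.5}
$$

By (3.1), $h=Q_2h\le C\omega(\eta)+C1_{\mathcal K_\eta}$. We apply $Q_z$, use (3.4), and fix $\eta$ small. This gives $Q_z1_{\mathcal K_\eta}\ge ch-C/z$. It is therefore enough to show that $Q_{z_0}1_{\mathcal K_{1-\theta}}\ge c1_{\mathcal K_\eta}$ for $z_0=8/\theta$.

Suppose that $\mu(x)\ge\eta$, and let $t_1=1/(2dz_0)$. Add a constant drift to $B(\cdot,x)$ on $[0,t_1]$. By (2.3), the drift can be chosen, independently of $\mu$, so that $\tau_{z_0}\le t_1$ with probability at least $3/4$. Up to time $\tau_{z_0}$, the mass outside $x$ is a semimartingale with drift at most $2dz_0$. Its mean at time $\tau_{z_0}\wedge t_1$ is thus at most $2$, and it exceeds $\theta z_0=8$ with probability at most $1/4$.

The event $\{\tau_{z_0}\le t_1,\ y_{\tau_{z_0}}/z_0\in\mathcal K_{1-\theta}\}$ therefore has probability at least $1/2$ with the drift. By Girsanov's theorem and the Cauchy–Schwarz inequality, its probability without the drift is bounded below. This proves (3.5).

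*Step 3: comparison with $h$.* Let $(\phi_z)_{z\geq1}$ be any family of translation invariant functions on $\mathcal P$, uniformly bounded and uniformly Lipschitz, such that $\phi_{zz'}\le Q_z\phi_{z'}$. We claim that, uniformly on $\mathcal P$,

$$
\phi_z\le s_0h+o(1),\qquad s_0:=\liminf_{z\to\infty}\phi_z(e_0)/h(e_0). \tag{3.6}
$$

By (3.4), there is a least $s_1\ge s_0$ such that $\phi_z\le s_1h+o(1)$. Suppose that $s_1>s_0$. Each element of $\mathcal K_{1-\theta}$ is within distance $2\theta$ of a translate of $e_0$. So, for some $\theta>0$ and along a sequence $z'\to\infty$,

$$
\phi_{z'}\le s_1h-\theta1_{\mathcal K_{1-\theta}}+a_{z'},\qquad 0\le a_{z'}\to0.
$$

Applying $Q_z$ gives $\phi_{zz'}\le(s_1-\theta c_\theta+Ca_{z'})h+O(1/z)$. For a large fixed $z'$, this contradicts the minimality of $s_1$.

*Step 4: conclusion.* If $j=1$, we apply (3.6) to $\phi_z$ at $e_0$ and find that $\phi_z(e_0)$ converges. For general $j$, let

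$$
O(\mu)=\sup\Big\{\limsup_z\phi_z(\vec\mu)-\liminf_z\phi_z(\vec\mu):\ \mu_1+\dots+\mu_j=\mu\Big\}.
$$

This function is bounded and translation invariant. It is Lipschitz, because any $\nu\in\mathcal P$ can be split at each site in the same proportions as $\mu$. By (3.3) and Fatou's lemma, $O\le Q_zO$. By the case $j=1$, $O(e_0)=0$. Applying (3.6) to the constant family $O$, we get $O=0$.

The last assertion follows by enclosing $1_{(1,\infty)}$ between a Lipschitz function and a slight dilation of it. The constant is positive by (3.2). ∎

**Lemma 3.3.** *We have $p\ge1+2/d$, and $\beta^2(p(\beta)-1)$ is nonincreasing on the weak disorder phase. In particular, $\beta_c<\infty$, and $p(\beta)>1+2/d$ for $\beta<\beta_c$.*

*Proof.* Fix $s>p$. By (3.5), $\mathbb P_{e_0}(\sigma_{2z}<\infty)>z^{-s}$ for some large $z$. Hence there is a $K$ such that, with probability at least $z^{-s}$, the solution started from $e_0$ and killed outside $[-K,K]^d$ reaches the value $z$ somewhere before time $K$.

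Restart from that time and site, and ask for $j$ successes in a row. This defines an event $H$, depending only on the noise in $[0,jK]\times[-jK,jK]^d$, with

$$
\mathbb P(H)\ge z^{-js},\qquad \mathbb E[W_0;H]\ge z^j\,\mathbb P(H).
$$

Let $R^{d+2}=Cj^{d+1}z^{js}$. For large $C$ and $j$, the set $[R^2,2R^2]\times[-R,R]^d$ contains $\lceil1/\mathbb P(H)\rceil$ disjoint translates of this box. Let $\Sigma$ count the corresponding translates of $H$ that occur. It is a binomial variable with mean in $[1,2]$. Since $P_t(x)\ge cR^{-d}$ on this set, for $1<q<p$ we have

$$
cR^{-d}z^j\le\mathbb E[W_0\Sigma]\le\|W_0\|_q\|\Sigma\|_{q/(q-1)}\le C.
$$

Letting $j\to\infty$ gives $s\ge1+2/d$.

For $\rho\in(0,1)$, the variable $W_0$ at intensity $\rho\beta$ is the image of $W_0$ at intensity $\beta$ under the Ornstein–Uhlenbeck operator with correlation $\rho$. By Nelson's theorem [21], this operator maps $L^q$ into $L^{1+(q-1)/\rho^2}$. This proves the monotonicity. The finiteness of $\beta_c$ follows from $1+2/d\le p\le1+4d/\beta^2$. ∎

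When $p>1+2/d$, we fix $q_0\in(1+2/d,\,p\wedge2)$ and set

$$
\alpha=1-\frac{1+2/d}{q_0},\qquad[\mu]=|\mu|_1^{1-\alpha}|\mu|_\infty^\alpha.
$$

It will be important that $\alpha$ does not depend on the exponent $q$ below.

**Lemma 3.4.** *Assume that $p>1+2/d$. For $q\in[q_0,p)$, $\mu\ge0$ and $T\ge1$,*

$$
\int_0^\infty\mathbb E|Z_t\mu|_q^q\,dt\le C_q[\mu]^q,\qquad\mathbb E|W_0-M_T|^q\le C_qT^{-\alpha}.
$$

*Proof.* Let $\bar q=q\wedge2$ and $\Gamma(t)=\mathbb E|Z_te_0|_q^q$. From $|P_t\mu|_\infty\le\min(|\mu|_\infty,C|\mu|_1t^{-d/2})$ we get

$$
\int_0^\infty|P_t\mu|_s^s\,dt\le C_s[\mu]^s,\qquad s\ge q_0. \tag{3.7}
$$

For bounded $\ell\ge0$, the variable $\langle\mu,Z_t\ell-P_t\ell\rangle$ is a stochastic integral with integrand $\beta P_{t-s}\mu(x)Z_s\ell(x)$. For $t\ge1$, the Burkholder–Davis–Gundy inequality gives

$$
\|\langle\mu,Z_t\ell-P_t\ell\rangle\|_q^{\bar q}\le C\int_0^t\sum_xP_{t-s+1}\mu(x)^{\bar q}\,\|Z_{s+1}\ell(x)\|_q^{\bar q}\,ds. \tag{3.8}
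$$

For $q\ge2$, we have used Minkowski's inequality. For $q<2$, we have split the bracket over sites and over time intervals of length in $[1/2,1]$, and used the subadditivity of $a\mapsto a^{q/2}$. The time shifts are justified by the monotonicity of $e^{2ds}P_s\mu(x)$ and by Doob's inequality for $e^{2ds}Z_s\ell(x)$.

For $\ell=e_{x'}$, the variable on the left of (3.8) has the law of $(Z_t\mu-P_t\mu)(x')$. Young's convolution inequality in $(t,x')$, together with (3.7) and (2.2), yields

$$
\int_0^T\mathbb E|Z_t\mu|_q^q\,dt\le C[\mu]^q\Big(1+\int_0^{T+1}\Gamma\Big). \tag{3.9}
$$

Thus, for $K\ge1$,

$$
\int_0^{T+K}\Gamma\le\int_0^K\Gamma+C\,\mathbb E\big([Z_Ke_0]^q\big)\Big(1+\int_0^{T+K}\Gamma\Big). \tag{3.10}
$$

This holds for every $\beta$, with $C$ locally bounded in $\beta$.

Now $\sup_tM_t\in L^q$, and $\int_0^\infty|Z_te_0|_2^2\,dt<\infty$ almost surely. By dominated convergence, the time averages of $\mathbb E([Z_te_0]^q)$ tend to zero. We choose $K$ with $C\,\mathbb E([Z_Ke_0]^q)<1/2$ and obtain $\int_0^\infty\Gamma<\infty$. The first estimate follows from (3.9).

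By convexity, $\Gamma(T)\le\Gamma(t)\,\mathbb EM_{T-t}^q$ for $t\le T$, so $\Gamma(T)\le C/T$. Taking $\ell=1$ and $t\to\infty$ in (3.8), we get $\|\langle\mu,W-1\rangle\|_q\le C[\mu]$. We condition on $\mathcal F_T$ and use Hölder's inequality:

$$
\mathbb E|W_0-M_T|^q\le C\,\mathbb E\big([Z_Te_0]^q\big)\le C(\mathbb EM_T^q)^{1-\alpha}\Gamma(T)^\alpha\le CT^{-\alpha}.\qquad∎
$$

Our last bound concerns the nonlinear equation.

**Lemma 3.5.** *Assume Hypothesis 2. Let $U$ solve (2.7), possibly killed outside a box, with deterministic $0\le U_0\le A\delta$. Let $s\le t_0/\varepsilon$, and let $\xi$ be a component of $U_s-\mathbb EU_s$. For $1<q<p$, summable $\mu\ge0$ and $T\geq0$,*

$$
\|\langle\mu,\xi\rangle\|_q\le C\delta\|\langle\mu,W-1\rangle\|_q,\qquad\|Z_{s,s+T}\,\xi(x)\|_q\le C\delta\|W_0-M_T\|_q,
$$

*where $C$ does not depend on $\varepsilon$, $\delta$, $s$, $T$ or the box.*

*Proof.* It is enough to work in a finite box. The derivative of the solution with respect to $U_{j,t}(x)$ solves the linearized equation, in which the reaction contributes the nonpositive potential $-kU^{k-1}$. Its absolute value is therefore dominated by the solution of

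$$
dY_i=\Big(\Delta Y_i+\varepsilon L\sum_{i'}Y_{i'}\Big)dt+\beta Y_i\,dB_i
$$

with the same datum at time $t$. The conditional mean of $Y$ at time $s$ is at most $e^{NLt_0}P_{s-t}e_x$. By (2.8), the integrand against $dB_j(t,x)$ in the Clark–Ocone representation of $\langle\mu,\xi\rangle$ is thus bounded in absolute value by

$$
CP_{s-t}\mu(x)\,U_{j,t}(x)\le C\delta\,P_{s-t}\mu(x)\,Z^{(j)}_t1(x).
$$

Up to the factor $C\delta$, this is the integrand of $\langle\mu,Z_s^{(j)}1-1\rangle$. The Burkholder–Davis–Gundy inequalities in both directions, and Doob's inequality, give the first bound.

For the second, take for $\mu$ the row of $Z_{s,s+T}$ indexed by $x$. It is independent of $\xi$ and has the law of $Z_Te_x$. ∎

## 4. The averaging result

We first construct the constant $\hat c$, and then prove the convergence of $u_\varepsilon$.

Let $\chi(s)=\min(s,1)^k$. For $K\ge1$, define

$$
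F_K(\ell)=\mathbb E\big(S_K\ell(0)\big)^k.
$$

Set $a=\min(1,P_K\ell(0))$ and $a'=\min(1,P_K|\ell-\ell'|(0))$. By (2.2), (2.4), (2.5) and the Cauchy–Schwarz inequality,

$$
|F_K(\ell)-F_K(\ell')|\le C_K(a+a')^{k-1}a',\qquad F_K(\ell)\le C_K\,\chi(P_K\ell(0)). \tag{4.1}
$$

The function $\ell\mapsto\chi(\ell(0))$ satisfies the same bounds.

By Lemma 3.1, $\mathbb E\chi(\delta\langle\mu,Z_t1\rangle)\le Cr(\delta)$ for $\mu\in\mathcal P$ and $\delta\le1/2$, and the same holds with $W$ in place of $Z_t1$. We use $S_t\delta\le S_{t-1,t}(\delta Z_{t-1}1)$ for $t\geq1$, and (2.2) for $t\le1$, to obtain

$$
\mathbb E\big(S_t\delta(0)\big)^k\le Cr(\delta),\qquad t\ge0. \tag{4.2}
$$

This requires only weak disorder.

From now on we assume Hypothesis 1. We call a family of random fields $\zeta_\delta$ *negligible* if $\mathbb E\chi(P_K|\zeta_\delta|(0))=o(r(\delta))$ for each $K$. Sums of negligible fields are negligible. By (4.1) and Hölder's inequality, adding a negligible field to $\delta W$ changes $\mathbb EF_K(\delta W)$ and $\mathbb E\chi(\delta W_0)$ by $o(r(\delta))$.

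A field is negligible in each of the following cases:

- **(N1)** For each $K$, $\mathbb EP_K|\zeta_\delta|(0)$ is smaller than every power of $\delta$.
- **(N2)** For all $q\in(1,p)$, we have $\sup_x\|\zeta_\delta(x)\|_q\le C_q\delta\|W_0-M_T\|_q$, where $T\ge\delta^{-\gamma}$ for some $\gamma>0$.

To check (N2) when $k<p$, take $q=k$. When $k\ge p$, Lemma 3.4 gives the bound $C\delta^{q+\alpha\gamma}$, and we take $q>p-\alpha\gamma$.

If $k>p$, the limit

$$
c_K=\lim_{\delta\to0}\delta^{-p}\,\mathbb EF_K(\delta W)
$$

exists. Indeed, Lemma 3.2 applies to $F_K((\ell-\eta)_+1_\Lambda)$ for finite $\Lambda$ and $\eta>0$. This truncation changes $\ell$ by at most $\ell1_{\Lambda^c}+\ell\wedge\eta$. For $\ell=\delta W$, Lemma 3.1 therefore gives, in the notation of (4.1),

$$
\mathbb E(a')^k\le C\delta^p\big(P_K1_{\Lambda^c}(0)^p+\eta^{k-p}\big),
$$

and we let $\Lambda\uparrow\mathbb Z^d$ and $\eta\downarrow0$.

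We can now define

$$
\hat c=\mathbb EW_0^k\ \ (k<p),\qquad\hat c=p\,c_W\ \ (k=p),\qquad\hat c=\inf_{K\ge1}c_K\ \ (k>p). \tag{4.3}
$$

Since $\hat f$ is Lipschitz and $n>1$, equation (1.3) has at most one nonnegative mild solution with $v(0)=v_0$ that is bounded on bounded time intervals.

**Theorem 4.1.** *Assume Hypotheses 1–3. Then $0<\hat c<\infty$, and (1.3) has such a solution $v$. For every $q\in[1,p)$ and every compact set $\mathcal C\subset(0,\infty)\times\mathbb R^d$,*

$$
\lim_{\varepsilon\to0}\ \sup_{(t,\sqrt\varepsilon x)\in\mathcal C}\mathbb E\big|u_\varepsilon(t,x)-v(t,\sqrt\varepsilon x)\Psi(t/\varepsilon,x)\big|^q=0. \tag{4.4}
$$

*In particular, for $t>0$ and $\varphi\in C_c(\mathbb R^d)$,*

$$
\varepsilon^{d/2}\sum_x\varphi(\sqrt\varepsilon x)u_\varepsilon(t,x)\longrightarrow\int\varphi(x)v(t,x)\,dx\qquad\text{in }L^1(\Omega).
$$

**Remark 4.2.**

1. If $\beta>\beta_c$, then $u_\varepsilon(t,x)\le Ae^{Lt}Z_{t/\varepsilon}1(x)\to0$ in probability, whatever $\kappa_\varepsilon\ge0$ is.

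2. We have $p(\beta_2)\le2$. By Lemma 3.3, $p<2$ on the nonempty interval $(\beta_2,\beta_c)$. On this interval, all reactions of order $k\ge2$ average to the same order $p\in(1+2/d,2)$.

3. On the same interval, consider the Lotka–Volterra reaction $\tilde u_i(a_i-\tilde u_i-\sum_{j\ne i}a_{ij}\tilde u_j)$, with arbitrary $a_{ij}\ge0$. Then $\tilde u/\kappa_\varepsilon$ solves (1.1) with $k=2$, $f_i(u)=a_iu_i$, and an additional loss term. It is dominated by the solution without that term, whose components are independent. The additional term, and hence the difference between the two solutions, has mean $O(\kappa_\varepsilon)$. So the limit is $\partial_tv_i=\Delta v_i+a_iv_i-\hat cv_i^p$, and competition between species disappears. A related mean-field mechanism is proposed in [1].

The proof rests on the following lemma, whose proof is postponed.

**Lemma 4.3.** *Under Hypothesis 1, we have $0<\hat c<\infty$ and*

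$$
\inf_{K\ge1}\limsup_{\delta\to0}\frac{\mathbb EF_K(\delta W)}{r(\delta)}\le\hat c. \tag{4.5}
$$

*For each $\theta>0$, there is a $\gamma_0>0$ such that, if $\log T/|\log\delta|\to\gamma\in(0,\gamma_0)$, then*

$$
\liminf_{\delta\to0}\frac{\mathcal A_T\delta(0)}{T\,r(\delta)}\ge\hat c-\theta. \tag{4.6}
$$

*Proof of Theorem 4.1.* *Step 1: compactness.* Let $m_s=\mathbb EU_s/\delta$ and $g_s=\mathbb EU_s^k/(\varepsilon\delta)$. Then

$$
\partial_sm=\Delta m+\varepsilon\big(\mathbb Ef(U/\delta)-g\big).
$$

By (2.8) and (4.2), the functions $m$, $g$ and $\mathbb Ef(U/\delta)$ are uniformly bounded for $s\le t_0/\varepsilon$. We regard them as functions of the macroscopic variables $(\varepsilon s,\sqrt\varepsilon x)$.

By Duhamel's formula and the local central limit theorem, we can extract a subsequence along which $m$ converges to a continuous function $v$, locally uniformly on $(0,\infty)\times\mathbb R^d$. We can also assume that $g$ and $\mathbb Ef(U/\delta)$ have weak-$*$ limits $\bar g$ and $\bar f$. Then $v$ is the mild solution of

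$$
\partial_tv=\Delta v+\bar f-\bar g,\qquad v(0)=v_0.
$$

*Step 2: local equilibrium.* We consider one component at a time. Let $(s,x)$ depend on $\varepsilon$ in such a way that $(\varepsilon s,\sqrt\varepsilon x)$ converges to a point of $(0,\infty)\times\mathbb R^d$. Let $v_*$ be the value of $v$ at that point. Take $T=\delta^{-\gamma}$, with $\gamma$ so small that $T\le\varepsilon^{-1/4}$, and write $Z=Z_{s-T,s}$.

For each $\theta>0$ and all small $\varepsilon$, we have $|m_{s-T}-v_*|\le\theta$ on a ball $D$ of radius $c_\theta\varepsilon^{-1/2}$ around $x$. Hence

$$
|ZU_{s-T}-\delta v_*\Psi(s)|\le\theta\delta\Psi(s)+\zeta, \tag{4.7}
$$

where

$$
\zeta=|Z(U_{s-T}-\mathbb EU_{s-T})|+C\delta|Z1-\Psi(s)|+C\delta Z1_{D^c}.
$$

After translation by $x$, the first two terms satisfy (N2), the first by Lemma 3.5. The third satisfies (N1). In particular, $\mathbb E\zeta(x)=o(\delta)$.

Moreover, $U_s\le e^{\varepsilon LT}ZU_{s-T}$, and the means of the two sides differ by $O(T\varepsilon\delta)$. As $\theta$ is arbitrary, we obtain

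$$
\mathbb E|U_s(x)/\delta-v_*\Psi(s,x)|\to0. \tag{4.8}
$$

It follows that $\bar f=\hat f(v)$.

*Step 3: upper bound for the reaction rate.* By (2.8),

$$
U_{s+K}\le e^{\varepsilon L(T+K)}S_{s,s+K}(ZU_{s-T}).
$$

Since $\zeta(x+\cdot)$ is negligible, (4.7) gives

$$
\mathbb EU_{s+K}(x)^k\le\mathbb EF_K\big(\delta(v_*+\theta)W\big)+o(r(\delta)).
$$

We have $r(\lambda\delta)\sim\lambda^n\varepsilon\delta$ for $\lambda>0$, and a time shift by $K$ does not affect the macroscopic point. So (4.5) yields $\limsup g\le\hat cv^n$ at every macroscopic point. By Fatou's lemma, $\bar g\le\hat cv^n$.

*Step 4: lower bound.* Let $0<\theta<v_*$, and take $\gamma<\gamma_0$. By (2.8), the properties of (2.6) and Jensen's inequality,

$$
e^{k\varepsilon LT}\int_0^TP_{T-t}\mathbb EU_{s+t}^k(x)\,dt\ \ge\ \mathcal A_T(\delta m_s)(x)\ \ge\ \mathcal A_T\big(\delta(v_*-\theta)\big)(x)-\delta P_T(v_*-\theta-m_s)_+(x).
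$$

The last term is smaller than every power of $\delta$. By (4.6),

$$
\liminf_{\varepsilon\to0}\frac1T\int_0^TP_{T-t}\,g_{s+t}(x)\,dt\ge(\hat c-\theta)(v_*-\theta)^n.
$$

These are averages of $g$ over a vanishing macroscopic range, so they also converge weakly to $\bar g$. By Fatou's lemma, and since $\theta$ is arbitrary, $\bar g\ge\hat cv^n$.

Thus $v$ solves (1.3), and the whole family converges by uniqueness. Now (4.8) gives (4.4) for $q=1$. The other exponents follow by interpolation, since $U_s\le C\delta Z_s1$. The last assertion follows from (4.4) and (3.1). ∎

### 4.1. Proof of Lemma 4.3

**The case $k\le p$.** By Lemma 3.2 and (4.3), $\mathbb E\chi(\delta W_0)\sim\hat c\,r(\delta)$. We split according to whether $Z_1\ell(0)\le1$. By (2.2), (2.5) and the Cauchy–Schwarz inequality,

$$
F_1(\ell)\le\mathbb E\chi(Z_1\ell(0))+C\min(1,P_1\ell(0))^{2p}.
$$

Take $\ell=\delta\Psi(0,\cdot)$. Since $Z_1\Psi(0)=\Psi(1)$, we get $\mathbb EF_1(\delta W)\le\mathbb E\chi(\delta W_0)+C\delta^p$. This proves (4.5).

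Now let $\gamma<(k-1)/2$ and $\eta=T^{-2/(k-1)}$. We have

$$
(S_t\delta)^k\ge\eta^k\chi(\delta Z_t1/\eta)-k\eta^{k-1}(\delta Z_t1-S_t\delta).
$$

For $t\le T$, the last term has mean $O(r(\delta)/T)$, by (2.6) and (4.2). For $t\ge\sqrt T$, (N2) shows that the mean of the first term is, uniformly in $t$,

$$
(\hat c+o(1))\,\eta^kr(\delta/\eta)\ge\hat c\Big(1-\frac{2\gamma}{k-1}-o(1)\Big)r(\delta).
$$

Integration in $t$ gives (4.6).

**The case $k>p$.** Here (4.5) holds by definition. Let $\gamma<1/(3d)$, and let $\Lambda$ be a cube of side $\lceil T\rceil$, so that $|\Lambda|\le\delta^{-1/3}$ for small $\delta$. In the rest of this proof,

$$
y_t=Z_t(\delta1_\Lambda),\qquad U_t=S_t(\delta1_\Lambda),\qquad\mathcal I=\mathbb E\int_0^T|U_t|_k^k\,dt,\qquad\mathcal N=|\Lambda|\,T\delta^p.
$$

We tile $\mathbb Z^d$ by translates of $\Lambda$. The subadditivity of $S_T$ gives $|\Lambda|\,\mathbb ES_T\delta(0)\le\mathbb E|U_T|_1$, that is,

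$$
\mathcal I\le|\Lambda|\,\mathcal A_T\delta(0). \tag{4.9}
$$

For $t\ge\sqrt T$, (N2) gives

$$
\mathbb E(S_t\delta(0))^k\le\mathbb EF_K(\delta Z_{t-K}1)=(c_K+o(1))\delta^p.
$$

Together with (4.2) and (4.9), this shows that $\limsup\mathcal I/\mathcal N\le\hat c$. It is therefore enough to prove that

$$
\liminf\mathcal I/\mathcal N\ge\hat c\qquad\text{and}\qquad\liminf\mathcal I/\mathcal N>0. \tag{4.10}
$$

*Step 1: the first appearance of a peak.* Let $\tilde\chi\geq\chi$ be the convex function that equals $s^k$ on $[0,1]$ and has slope $k$ afterwards. It is superadditive. The same tiling and Lemma 3.1 give, for all $z>0$,

$$
\sum_x\mathbb E\chi(y_t(x)/z)\le|\Lambda|\,\mathbb E\tilde\chi(\delta M_t/z)\le C|\Lambda|(\delta/z)^p. \tag{4.11}
$$

We apply (2.3) between $\sigma_z$ and the next integer time, and sum (4.11) over integer times. This gives $\mathbb P(\sigma_z\le T)\le Cz^{-p}\mathcal N$.

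Choose $\eta_0$ with $\omega(\eta_0)\le4^{-p}$. For $z\ge\delta|\Lambda|$, (3.1) gives

$$
\mathbb P(\tau_{2z}\le T)\le4^{-p}\,\mathbb P(\tau_z\le T)+\mathbb P(\sigma_{\eta_0z}\le T).
$$

Fix $\eta\in(0,1]$ and write $\tau=\tau_\eta$. Iterating, we obtain for small $\delta$

$$
\mathbb P(\tau\le T)\le C(\delta|\Lambda|/\eta)^{2p}+C\eta^{-p}\mathcal N\le C\eta^{-p}\mathcal N. \tag{4.12}
$$

Since $U\le y\le\eta$ before time $\tau$, optional stopping and (4.11) give

$$
\mathbb E|y_{\tau\wedge T}-U_{\tau\wedge T}|_1=\mathbb E\int_0^{\tau\wedge T}|U_t|_k^k\,dt\le\mathbb E\int_0^{\tau\wedge T}|y_t|_k^k\,dt\le C\eta^{k-p}\mathcal N. \tag{4.13}
$$

*Step 2: comparison with a reaction of duration $K$.* Let

$$
V_t=S_{t-K,t}\,y_{t-K},\qquad\mathcal I_K=\mathbb E\int_K^{T-K}|V_t|_k^k\,dt.
$$

If $x$ is at distance at least $T^{3/4}$ from $\Lambda^c$, then $P_t1_{\Lambda^c}(x)\le Ce^{-c\sqrt T}$ for $t\le T$. By (N1) and (N2), $\mathbb EV_t(x)^k=(c_K+o(1))\delta^p$, uniformly over such $x$ and over $t\in[\sqrt T,T]$. Hence

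$$
\mathcal I_K\ge(\hat c-o(1))\mathcal N.
$$

To bound $\mathcal I_K$ from above, we split the time integral into three parts.

- For $t\le\tau$, we have $V_t\le y_t$. By (4.13), the contribution is at most $C\eta^{k-p}\mathcal N$.

- For $\tau<t\le\tau+K$, we have $V_t\le S_{\tau,t}\,y_\tau$. Given $\mathcal F_\tau$, the contribution is at most
$$
|\mathcal A_Ky_\tau|_1\le|\mathcal A_KU_\tau|_1+|y_\tau-U_\tau|_1,
$$
and it vanishes unless $\tau\le T-K$. The first term on the right is the conditional mean of $\int_\tau^{\tau+K}|U_t|_k^k\,dt$. So this part contributes at most $\mathcal I+C\eta^{k-p}\mathcal N$.

- For $t>\tau+K$, we have $V_t\le S_{t-1,t}\,y_{t-1}$. By (4.1), $\mathbb E[|V_t|_k^k\,|\,\mathcal F_{t-1}]\le C|y_{t-1}|_{q_0}^{q_0}$, with $C$ independent of $K$. By the strong Markov property and convexity, the contribution is at most
$$
C\,\mathbb P(\tau\le T)\int_{K-1}^\infty\mathbb E|Z_te_0|_{q_0}^{q_0}\,dt.
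$$

With (4.12), we conclude that

$$
\hat c\le\liminf\frac{\mathcal I}{\mathcal N}+C\eta^{k-p}+C\eta^{-p}\int_{K-1}^\infty\mathbb E|Z_te_0|_{q_0}^{q_0}\,dt.
$$

We let $K\to\infty$, using Lemma 3.4, and then $\eta\to0$. This proves the first part of (4.10).

*Step 3: positivity.* Take $\eta=1$. For $t\ge\sqrt T$ and $q$ close to $p$, Lemmas 3.2 and 3.4 give

$$
\mathbb P(\delta M_t\ge2)\ge\mathbb P(\delta W_0\ge3)-\delta^q\,\mathbb E|W_0-M_t|^q\ge c\delta^p.
$$

So $\mathbb P(y_t(x)\ge1)\ge c\delta^p$ for the pairs $(t,x)$ considered in Step 2. Since $y_t(x)\ge1$ implies $\tau\le t$, Lemma 3.4 yields

$$
c\mathcal N\le\int_0^{T-1}\sum_x\mathbb P(y_t(x)\ge1)\,dt\le C\,\mathbb E\big[|y_\tau|_\infty^{\alpha q_0};\tau\le T-1\big].
$$

In view of (4.12), there is an $s_0>0$ such that

$$
\mathbb P(\tau\le T-1,\ |y_\tau|_\infty\ge2s_0)\ge c\mathcal N.
$$

On this event, either $|y_\tau-U_\tau|_1\ge s_0$ or $|U_\tau|_\infty\ge s_0$. By the equality in (4.13), the first alternative has probability at most $\mathcal I/s_0$. In the second, the mean mass lost during the next unit of time is at least $|\mathcal A_1(s_0e_0)|_1>0$, so its probability is at most $C\mathcal I$. Thus $\mathcal I\ge c\mathcal N$, and (4.10) follows. ∎

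## 5. Behavior near the extinction threshold

Let $U^A$ be the solution of (1.4) with constant initial datum $A>0$. By (2.5) and Jensen's inequality, $\sup_A\mathbb EU_t^A(0)$ is finite for $t\ge1$ and eventually nonincreasing along time increments of length at least one, so it has a limit. We set

$$
\varrho(b)=\lim_{t\to\infty}\sup_A\mathbb EU_t^A(0).
$$

For $b=0$ and fixed $A$, we write $m(t)=\mathbb EU_t^A(0)$.

**Theorem 5.1.** *Let $d\ge3$, $k>1$ and $0<\beta<\beta_c$. Then*

$$
\lim_{b\downarrow0}\frac{\hat c\,r(\varrho(b))}{b\,\varrho(b)}=1,\qquad\lim_{t\to\infty}\frac{\hat c\,(n-1)\,t\,r(m(t))}{m(t)}=1.
$$

*In particular, (1.5) holds when $k\neq p$.*

**Theorem 5.2.** *Let $d\ge3$, $k>1$ and $\beta=\beta_c$, and set $\nu=\max\big(\frac1{k-1},\frac d2\big)$. Then*

$$
\varrho(b)=b^{\nu+o(1)}\quad(b\downarrow0),\qquad m(t)=t^{-\nu+o(1)}\quad(t\to\infty).
$$

### 5.1. Proof of Theorem 5.1

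*Step 1: decay at $b=0$.* We regard $\Theta(\delta)=1/\varepsilon$ as a function of small $\delta$. It is decreasing and regularly varying with index $1-n$, and $\Theta(\delta)\sim\delta/r(\delta)$. Let $c_*=\hat c(n-1)$. For $f=0$ and $v_0=1$, the solution of (1.3) is $(1+c_*t)^{-1/(n-1)}$. Theorem 4.1 gives

$$
\Theta\big(\mathbb ES_{t\Theta(\delta)}\delta(0)\big)=(1+c_*t+o(1))\,\Theta(\delta). \tag{5.1}
$$

By monotonicity, this holds locally uniformly in $t\ge0$.

For $\delta\le A$, we have $m(s)\ge\mathbb ES_s\delta(0)$. We choose $\delta$ with $\Theta(\delta)=s/t$, let $s\to\infty$, and then let $t\to\infty$. This gives $\limsup\Theta(m(s))/s\le c_*$.

In the other direction, $m'\le-m^k$, so $m(s)\to0$. By Jensen's inequality, $m(s+s')\le\mathbb ES_{s'}(m(s))(0)$. Hence, for $0\le s'\le\Theta(m(s))$,

$$
\Theta(m(s+s'))\ge(1-o(1))\,\Theta(m(s))+c_*s'.
$$

We sum along the times $s_{j+1}=s_j+\Theta(m(s_j))$, and use the inequality once more between these times. We obtain $\liminf\Theta(m(s))/s\ge c_*$.

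*Step 2: upper bound for $\varrho$.* With $b=\varepsilon$, equation (1.4) is (2.7) for $f(u)=u$. We must show that

$$
\varrho(\varepsilon)/\delta\to\bar v:=\hat c^{-1/(n-1)}.
$$

The function $\Phi(A)=\mathbb EU^A_{1/\varepsilon}(0)$ is continuous, increasing and concave, and $\Phi(0)=0$. By Jensen's inequality, $\varrho\le\Phi(\varrho)$. If $v_1>\bar v$, Theorem 4.1 gives $\Phi(\delta v_1)<\delta v_1$ for small $\varepsilon$. Since $\Phi(A)/A$ is nonincreasing, $\varrho\le\delta v_1$.

*Step 3: lower bound.* We use a block construction, as in [19]. Fix $0<v_1<v_2<\bar v$, and choose $A$ so that

$$
\mathbb E[(v_2W_0)\wedge A]=v_1+3\theta,\qquad\theta>0.
$$

For $j\in\mathbb Z$, let $D_j$ be the set of sites $x$ with $\sqrt\varepsilon x\in[j,j+1)\times[0,1)^{d-1}$. We call a configuration $\ell$ *good at $j$* if the average of $(\ell/\delta)\wedge A$ over $D_j$ is at least $v_1$.

We claim that there are $t_0$ and $R$ with the following property. Start (1.4) from $(\ell\wedge A\delta)1_{D_0}$, and kill it outside $\varepsilon^{-1/2}[-R,R]^d$. Then, uniformly over $\ell$ good at $0$, the solution at time $t_0/\varepsilon$ is good at $1$ and at $-1$ with probability tending to one.

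Any weak limit $v_0$ of the rescaled initial data is bounded by $A$, is supported in the unit cube, and has integral at least $v_1$. So $v(1)$ is bounded below on that cube by a fixed positive constant. Every nonzero, bounded, nonnegative solution of $\partial_tv=\Delta v+v-\hat cv^n$ converges to $\bar v$ locally uniformly [2]. By comparison, there is a $t_0$, independent of $v_0$, such that $v(t_0)\ge v_2$ on the two neighboring cubes.

We now use weak compactness of the initial data, (4.4), and the ergodic theorem for $\Psi$. For the solution without killing, they show that the averages of $(U/\delta)\wedge A$ over $D_{\pm1}$ exceed $v_1+2\theta$ with probability tending to one.

Killing lowers the mean of $U(x)/\delta$ by at most $Ae^{t_0}$ times the probability that the random walk from $x$ leaves the box before time $t_0/\varepsilon$. For large $R$, this is at most $\theta$ on $D_{\pm1}$. By Lemma 3.5, (3.1) and interpolation, the averages of $U/\delta$ over $D_{\pm1}$ concentrate around their means, with or without killing. This proves the claim.

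Now start from $U_0=A\delta$, which is good everywhere. For $i+j$ even, call $(j,i)$ *closed* if $U_{it_0/\varepsilon}$ is good at $j$ and the corresponding translate of the event in the claim fails. By the Markov property, any $J$ sites at mutual distance larger than $2R+2$ are all closed with probability at most $\gamma_\varepsilon^J$, where $\gamma_\varepsilon\to0$.

Under this condition, the contour estimate for dependent oriented percolation [9, Section 4] shows that a given site is joined to level zero by an open path with probability $1-o(1)$, uniformly in the site. Goodness propagates along open paths, by comparison. Therefore $\varrho(\varepsilon)\ge(1-o(1))v_1\delta$. ∎

### 5.2. Proof of Theorem 5.2

**Lemma 5.3.** *Weak disorder holds at $\beta_c$, and $p(\beta)\to1+2/d$ as $\beta\uparrow\beta_c$.*

*Proof.* We use the quadratic functional of Carmona and Hu [6], as in [16]. Fix $\beta_1\in(\beta_2,\beta_c)$. Choose $t_1$ so that $G=\int_0^{t_1}P_{2t}(\cdot)\,dt$ satisfies $\beta_1^2G(0)>1$. Since $2\Delta G=P_{2t_1}(\cdot)-e_0$, the drift of $\langle y_t,G*y_t\rangle$ is at least $(\beta_1^2G(0)-1)|y_t|_2^2$ whenever $\beta\ge\beta_1$.

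Let $\mu\in\mathcal P$ with $|\mu|_\infty<\eta$. Up to time $\tau_2\wedge\sigma_\eta$, this functional is at most $2t_1\eta$. So the bracket of the mass at that time has mean at most $C\eta$, and $\mathbb P_\mu(\tau_2<\sigma_\eta)\le C\eta$. By Lemma 3.1,

$$
\pi(2z)\le C\eta\,\pi(z)+(\eta z)^{-p},
$$

uniformly in $\beta\in[\beta_1,\beta_c)$. As $p\le2$ there, we get $\pi(z)\le Cz^{-p_*}$ uniformly, where $p_*=\lim_{\beta\uparrow\beta_c}p(\beta)\geq1+2/d$. We let $\beta\uparrow\beta_c$ at fixed $t$. It follows that, at $\beta_c$, the martingale $M_t$ is bounded in $L^q$ for every $q<p_*$.

Suppose that $p_*>1+2/d$. The proof of Lemma 3.4 then applies at $\beta_c$, with $q=q_0$. It gives a $K$ for which the factor $C\,\mathbb E([Z_Ke_0]^q)$ in (3.10) is smaller than $1/2$. By continuity, this remains true for some $\beta>\beta_c$, and then $\int_0^\infty\Gamma<\infty$. Splitting the bracket as in (3.8) gives

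$$
\sup_t\mathbb E|M_t-1|^q\le C\int_0^\infty\Gamma<\infty.
$$

This contradicts the definition of $\beta_c$. ∎

*Upper bounds.* For $\beta'<\beta_c$, write $\beta_cB=\beta'B'+\beta''B''$, with $B'$ and $B''$ independent. By Jensen's inequality, $\mathbb E[U|B']$ is a subsolution of (1.4) with intensity $\beta'$. Hence $\varrho(b)$ and $m(t)$ at $\beta_c$ are at most their values at $\beta'$. We apply Theorem 5.1 and let $\beta'\uparrow\beta_c$.

*Lower bounds.* Fix $\nu'>\nu$, and consider (2.7) with $\delta=\varepsilon^{\nu'}$. By Lemmas 5.3 and 3.3, $p(\beta_c)\ge1+2/d$, so $r(\delta)=o(\varepsilon\delta)$. By (4.2),

$$
m(1/\varepsilon)\ge\delta-Cr(\delta)/\varepsilon\ge\delta/2
$$

for small $\varepsilon$.

Steps 1 and 2 in the proof of Theorem 4.1 use only (4.2), Lemma 3.5 and the convergence $\|W_0-M_T\|_q\to0$ for $q<p$. They therefore apply at $\beta_c$, and now $g\to0$. So (4.4) holds with $\hat c$ replaced by $0$.

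Nonzero nonnegative solutions of $\partial_tv=\Delta v+v$ tend to infinity locally uniformly. The block construction of Section 5.1 thus applies with $v_1=1$ and $v_2=2$, and gives $\varrho(\varepsilon)\ge\delta/2$ for small $\varepsilon$. Letting $\nu'\downarrow\nu$ completes the proof. ∎
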